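# Slice boundary links are algebraically boundary slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Seifert form of a slice boundary link is metabolic. As a consequence, a boundary link of dimension at least two is slice if and only if it is boundary slice.

*2020 Mathematics Subject Classification:* 57K10, 57K45, 57N70.

## 1. Introduction

A link of $n$-spheres in $S^{n+2}$ is *slice* if its components bound disjoint discs in the ball. It is a *boundary link* if they bound disjoint Seifert hypersurfaces in the sphere. It is *boundary slice* if the discs can be chosen so that the closed manifolds formed by discs and hypersurfaces bound disjoint submanifolds of the ball. Levine [Le1] showed that a knot of odd dimension $n\ge3$ is slice exactly when its Seifert form is metabolic. The work of Cappell–Shaneson [CS], Ko [Ko] and Mio [Mi] extends this criterion to links, and Sheiham [Sh] found a complete set of invariants. However, these results characterize boundary slice links, not slice links.

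This leaves a long-standing question: *is a slice boundary link boundary slice?* (See for instance [Fr, Ci2, CLR].) The difficulty is that the map from the link group to the free group, defined by the Seifert hypersurfaces, need not extend over the exterior of the discs. Partial obstructions come from quotients of the free group that do extend. They include the Fox–Milnor condition of Kawauchi [Ka] and Nakagawa [Na], the signatures of Smolinsky [Sm], Levine [Le2], Cha–Ko [CKo] and Friedl [Fr], and the invariants of iterated $p$-covers of Cha [Cha]. See [CCS] for recent work on algebraic concordance of general links.

Splicing provides the best known test cases. The Bing double of a knot $K$ is a splice of $K$ with the Borromean rings, and by [Ci1] its Conway function retains no trace of $K$. Cimasoni [Ci2] proved that $K$ is algebraically slice if its Bing double is boundary slice. Removing the word "boundary" required further arguments, due to Cha–Livingston–Ruberman [CLR] and, for iterated doubles, to Cha–Kim [CKi].

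Here we show that the whole Seifert form is an obstruction to sliceness, in every odd dimension and for any number of components. This answers the question for $n\ge2$, and settles its algebraic part for $n=1$. Like [CO, Le2, Cha], we use covers of prime power degree. The new ingredient is the cup product of two classes of the slice exterior twisted by two *independent* characters. We show that it vanishes on each Seifert hypersurface separately, which produces an isotropic subspace of the Seifert form itself.

Section 2 collects the material on Seifert forms and covering graphs. In Section 3 we state the main result (Theorem 3.1) and derive Corollaries 3.2 to 3.5. The proof occupies Section 4.

## 2. Preliminaries

We recall Seifert forms in the module language of [Fa, Sh], and attach to them two matrices depending on a representation. Throughout, $F$ is the free group on $x_1,\dots,x_m$, and fields have characteristic zero.

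**Seifert forms.** A *Seifert form* consists of the following data:

- a finite-dimensional vector space $V=V_1\oplus\dots\oplus V_m$;
- a nondegenerate symmetric or skew-symmetric form $b$ for which the $V_i$ are mutually orthogonal;
- an endomorphism $E$ whose adjoint is $E^*=1-E$.

Let $\pi_i$ be the projection onto $V_i$. The unital algebra $\mathcal A$ generated by $E$ and the $\pi_i$ is closed under adjoints. A subspace is *graded* if it is stable under the $\pi_i$, and a *submodule* if it is stable under $\mathcal A$.

A *metabolizer* is a submodule $P$ with $P=P^\perp$, and $V$ is *metabolic* if it has one. We call $V$ *anisotropic* if it has no nonzero isotropic submodule. If $P$ is an isotropic submodule, then $P^\perp/P$ is a Seifert form. It is anisotropic if $P$ is maximal.

**Lemma 2.1.**

1. *Let $P$ be an isotropic submodule and $C$ a graded subspace with $C^\perp\subset C$. The image $C_0$ of $C\cap P^\perp$ in $P^\perp/P$ satisfies $C_0^\perp\subset C_0$. If $C$ is a metabolizer, so is $C_0$.*
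2. *A Seifert form over $\mathbb Q$ which becomes metabolic over a number field of odd degree is metabolic.*

*Proof.* The first statement follows from $((C\cap P^\perp)+P)^\perp=(C^\perp\cap P^\perp)+P$.

For the second we use Scharlau's transfer. A number field $k_1$ of odd degree has a $\mathbb Q$-linear form $\phi$ such that $\phi(xy)$ is isometric to $\langle1\rangle\perp h$ with $h$ hyperbolic [La, VII.1]. A metabolizer over $k_1$ is then a rational metabolizer of $V\perp(V\otimes h)$. Apply the first statement with $P$ a metabolizer of $V\otimes h$. ∎

**Boundary links.** Let $L\subset S^{2q+1}$, $q\ge1$, be a smooth oriented link with disjoint connected Seifert hypersurfaces $\Sigma_1^\circ,\dots,\Sigma_m^\circ$. Set $V_i=H_q(\Sigma_i^\circ;\mathbb Q)$ and
$$b(u,v)=\operatorname{lk}(u^+,v)-\operatorname{lk}(u^-,v),$$
where $u^\pm$ are the two push-offs. Up to sign, $b$ is the intersection form. Define $E$ by
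$$\operatorname{lk}(u^+,v)=b(u,Ev),\qquad\text{so that}\qquad \operatorname{lk}(u^-,v)=b(u,(E-1)v).$$
This is a Seifert form. It is metabolic exactly when the linking form vanishes on a graded subspace of half the dimension, that is, when the Seifert matrix is null-cobordant in the sense of [Ko].

Call a Seifert form over an algebraic extension of $\mathbb Q$ *integral* if it comes from a form over a number field having a $\mathbb Z$-lattice stable under $E$ and the $\pi_i$. The form of a link is integral. Integrality passes to algebraic extensions of scalars, to the forms $P^\perp/P$, and to nondegenerate submodules.

**The matrices $A$ and $G$.** For a representation $\rho$ of $F$ on a vector space $X$, define endomorphisms of $V\otimes X$ by
$$z=\sum_i\pi_i\otimes\rho(x_i),\qquad A(\rho)=E-z(E-1)=1+(z-1)E^*,\qquad G(\rho)=E\,A(\rho)^{-1},$$
the last one when $A(\rho)$ is invertible. For the trivial representation, $A=1$ and $G=E$. In general,
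$$z(E-1)A^{-1}=G-1,\qquad A^{-1}=G-z^{-1}(G-1).\tag{1}$$
Let $X$ be finite-dimensional and let $\rho^\vee$ be the dual representation. The adjoint of $A(\rho^\vee)$ is $1+E(z^{-1}-1)$. It has the same determinant as $1+(z^{-1}-1)E=z^{-1}A(\rho)$, so
$$\det A(\rho^\vee)=\det A(\rho)/\det z.\tag{2}$$

**Covering graphs.** A *$2$-quotient* is a finite $2$-group $Q$ with an epimorphism $F\to Q$. We say that $Q'$ *dominates* $Q$ if $F\to Q$ factors through $Q'$. The *girth* of $Q$ is the length of the shortest nontrivial word in the kernel. Since $F$ is residually a $2$-group, every $2$-quotient is dominated by others of arbitrarily large girth.

The Cayley graph $\Gamma$ of $Q$ has an edge $e=(g,i)$, with label $i$, from $g$ to $gx_i$. The group $Q$ acts on it from the left. Given weights $t=(t_e)$, let $F$ act on functions on $Q$ by
$$(\rho_t(x_i)\varphi)(g)=t_{(g,i)}\,\varphi(gx_i).$$
Write $A(t)$ and $G(t)$ for the resulting matrices, $G_{g,h}$ for the $\operatorname{End}(V)$-valued entries of $G(t)$, and $\Delta_Q(t)=\det A(t)$.

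If $V$ is integral, then $\Delta_Q(1)\neq0$. Indeed, after restricting scalars to $\mathbb Q$, the matrix $A(1)$ comes from a matrix over the local ring $\mathbb Z_2[Q]$ that is the identity modulo the radical. Hence $G(t)$ is defined when the $t_e$ are indeterminates.

Rescaling the basis of delta functions changes $t$ by a coboundary. Therefore $\Delta_Q$ only involves monomials $t^c$ with $c\in H_1(\Gamma;\mathbb Z)$. For the same reason, we may set $t_e=1$ on a maximal tree when testing whether an entry of $G$ is a Laurent polynomial.

**A theorem of Oliver.** For a finite $p$-group $Q$, let $SK_1(\mathbb Z_p[Q])$ be the kernel of $K_1(\mathbb Z_p[Q])\to K_1(\mathbb Q_p[Q])$. It consists of the classes with determinant $1$ in every irreducible representation over $\overline{\mathbb Q}_p$. By [Ol, Theorem 8.6], it is naturally isomorphic to the quotient of $H_2(Q;\mathbb Z)$ by the classes coming from abelian subgroups.

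**Lemma 2.2.** *Let $u_Q\in SK_1(\mathbb Z_2[Q])$ be a compatible family indexed by all $2$-quotients. Then every $u_Q$ is trivial.*

*Proof.* Write $Q=F/J$. By Hopf's formula, $H_2(Q)$ is the torsion subgroup of the finitely generated abelian group $J/[F,J]$. Choose $2^a$ annihilating $H_2(Q)$, and set $J'=[F,J]J^{2^a}$. The image of $J'$ in $J/[F,J]$ is torsion-free, so $H_2(F/J')\to H_2(Q)$ is zero. Hence $u_{F/J'}$ has trivial image $u_Q$. ∎

## 3. The results

**Theorem 3.1.** *Let $L$ be a boundary link in $S^{2q+1}$, $q\ge1$. Suppose that $L$ is slice or, more generally, that its components bound disjoint locally flat discs in a topological $\mathbb Z/2$-homology ball with boundary $S^{2q+1}$. Then the Seifert form of any system of disjoint Seifert hypersurfaces for $L$ is metabolic.*

The first consequence answers the question of the introduction in all dimensions but the classical one.

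**Corollary 3.2.** *For $n\ge2$, a boundary link of $n$-spheres in $S^{n+2}$ is slice if and only if it is boundary slice.*

*Proof.* For even $n$, every boundary link is boundary slice [CS]. For odd $n\ge3$, a boundary link with metabolic Seifert form is boundary slice [Ko, Mi]. Now apply Theorem 3.1. ∎

**Corollary 3.3.** *There is an algorithm which decides, from a Seifert matrix, whether a boundary link of odd dimension $n\ge3$ is slice.*

*Proof.* Sheiham [Sh] gives an algorithm deciding whether it is boundary slice. ∎

For classical links, every invariant of the Witt class of the Seifert form becomes an obstruction to sliceness. For example, the Fox–Milnor condition holds for all representations of the free group, with no restriction on their image.

**Corollary 3.4.** *Let $V$ be the Seifert form of an odd-dimensional slice boundary link. There is a submodule $P$ such that, for every finite-dimensional representation $\rho$ of $F$,*
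$$\det A(\rho)=\det A_P(\rho)\,\det A_P(\rho^\vee)\prod_i\det\rho(x_i)^{\dim V_i/2},$$
*where $A_P$ is the restriction of $A$ to $P\otimes X$.*

*Proof.* Take a metabolizer $P$. Then $b$ pairs $P$ perfectly with $V/P$, and the computation giving (2) expresses the determinant on $V/P$ in terms of $\det A_P(\rho^\vee)$. ∎

A *boundary string link* is a string link whose strings, closed by the standard arcs in $\partial(D^2\times I)$, bound disjoint Seifert surfaces.

**Corollary 3.5.** *The Witt class of the Seifert form is an additive concordance invariant of boundary string links.*

*Proof.* Stacking adds Seifert forms, and passing to the concordance inverse replaces $b$ by $-b$. If $\sigma_0$ and $\sigma_1$ are concordant, the closure of $\sigma_0\sigma_1^{-1}$ is a slice boundary link. Its Seifert form is metabolic by Theorem 3.1. ∎

Theorem 3.1 fails for rational homology balls, as the figure-eight knot shows. For $n=1$, a metabolic Seifert form does not suffice to construct discs, and we do not know whether slice boundary links in $S^3$ are geometrically boundary slice.

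## 4. Proof of Theorem 3.1

We begin by reducing the theorem to a topological statement and an algebraic one. Let $k=\overline{\mathbb Q}$, and let $k_0$ be the fixed field of a Sylow pro-$2$ subgroup of $\operatorname{Gal}(k/\mathbb Q)$. Every number field in $k_0$ has odd degree.

A graded subspace $C$ of an integral Seifert form is called *$Q$-regular* if $b(u,G_{g,h}v)$ is a Laurent polynomial for all $u,v\in C$ and $g,h\in Q$.

**Proposition 4.1.** *Let $L$ be as in Theorem 3.1, with Seifert form $V$ of dimension $d>0$. For every $2$-quotient $Q$ of girth greater than $48d^5$, there is a $Q$-regular subspace $C\subset V\otimes k_0$ with $C^\perp\subset C$.*

**Proposition 4.2.** *For every anisotropic integral Seifert form over $k_0$, there is a $2$-quotient $Q_0$ such that, if $Q$ dominates $Q_0$, the only $Q$-regular subspace is zero.*

Assume both propositions. Let $P$ be a maximal isotropic submodule of $V\otimes k_0$, and apply Proposition 4.2 to $P^\perp/P$. Choose $Q$ of large girth dominating $Q_0$, and take $C$ from Proposition 4.1.

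For $u,v\in P^\perp$, the function $b(u,G_{g,h}v)$ can be computed in $P^\perp/P$. So the subspace $C_0$ of Lemma 2.1 is $Q$-regular, hence zero. Since $C_0^\perp\subset C_0$, we get $P^\perp=P$. This metabolizer is defined over a number field of odd degree, and Lemma 2.1 gives the theorem.

We turn to Proposition 4.2. Let $V$ be an anisotropic integral form over $k_0$. Define a subspace $I_Q\subset\operatorname{End}(V)$ as follows: a linear form $\lambda$ annihilates $I_Q$ if and only if all the functions $\lambda(\pi_jG_{g,h}\pi_i)$ are Laurent polynomials. Thus $I_Q$ is spanned by the polar parts of $G$. We have $I_Q\subset\mathcal A$ and $\pi_jI_Q\pi_i\subset I_Q$.

Suppose that $Q'$ dominates $Q$, and give each edge of its Cayley graph the weight of its image in $\Gamma$. Then $\Delta_{Q'}$ remains nonzero, and $\rho_t$ is the subrepresentation of functions pulled back from $Q$. Hence $I_Q\subset I_{Q'}$. So there is a largest subspace $I$ among the $I_Q$, and $I=I_Q$ for all $Q$ dominating some $Q_0$.

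**Lemma 4.3.** *The subspace $I$ is a two-sided ideal of $\mathcal A$.*

*Proof.* Let $\lambda$ annihilate $I$, and let $Q$ dominate $Q_0$. Write $p_g$ for multiplication by the indicator function of $g\in Q$. Differentiating $G=EA^{-1}$ and using (1), we get
$$t_e\frac{\partial G}{\partial t_e}=G\,(\pi_i\otimes p_g)\,(G-1),\qquad e=(g,i).\tag{3}$$
Applying $\lambda$ to the $\operatorname{End}(V)$ factor, form the matrix
$$\Phi(t,t')=\lambda\big(G(t)\,(\pi_i\otimes p_g)\,(G(t')-1)\big).$$
We claim that its entries are Laurent polynomials in $(t,t')$.

Let $\sigma=(\sigma_e)$ be a family in the group $\mu$ of $2^a$-th roots of unity. Let $F$ act on $Q\times\mu$ by $(h,\zeta)x_j=(hx_j,\zeta\sigma_{(h,j)})$. Its image is a $2$-quotient $Q'$ dominating $Q$. The orbit of $(1,1)$ defines a function $\omega\colon Q'\to\mu$ with
$$\omega(h'x_j)=\sigma_{(h,j)}\,\omega(h')\qquad\text{for $h'$ over $h$.}$$
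With pulled-back weights, the functions $\omega\varphi$, where $\varphi$ is a function on $Q$, form a subrepresentation isomorphic to $\rho_{\sigma t}$.

Now write (3) for $Q'$ and the edges $(g',i)$ with $g'$ over $g$. After applying $\lambda$, these are matrices of Laurent polynomials. Add them with coefficients $\omega(g')^{-1}$, specialize to pulled-back weights, and apply the result to $\omega\varphi$. We obtain the pull-back of $\Phi(t,\sigma t)\varphi$. So $\Phi(t,\sigma t)$ is Laurent in $t$ for every $\sigma$.

Let $\Psi$ be an entry of $\Delta_Q(t)\Delta_Q(t')\Phi$. It is a Laurent polynomial, which we write as $\sum_\nu(t'/t)^\nu\Psi_\nu(t)$. We have shown that $\Delta_Q(t)$ divides $\sum_\nu\sigma^\nu\Psi_\nu(t)$ for all families $\sigma$ of $2$-power roots of unity. The characters $\sigma\mapsto\sigma^\nu$ are linearly independent, so $\Delta_Q(t)$ divides $\Psi$. By symmetry, so does $\Delta_Q(t')$. These two polynomials have no variable in common, and the claim follows.

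Set $t'=1$ and apply $\Phi$ to the constant function, on which $G(1)$ acts as $E$. We find that $\lambda(G_{h,g}\pi_i(E-1))$ is Laurent. Since $\lambda$ may be replaced by $\lambda(\pi_j\,\cdot)$, the form $\lambda(\cdot\,(E-1))$ annihilates $I$. Hence $IE\subset I$. Setting $t=1$ and summing the rows of $\Phi$ gives $EI\subset I$ in the same way. ∎

**Lemma 4.4.** *Let $U$ be a nonzero anisotropic integral Seifert form over $k_0$. For some $2$-quotient, the matrix $G(t)$ of $U$ is not a Laurent polynomial.*

*Proof.* The maps $\pi_iE$ and $\pi_i(E-1)$ are onto $U_i$. Otherwise, some nonzero $u\in U_i$ is orthogonal to the image of one of them, so $Eu=u$ or $Eu=0$. As $E+E^*=1$, the vector $u$ then spans an isotropic submodule.

Suppose that $G(t)$ is always Laurent. By (1), every $\Delta_Q$ is a unit, that is, a scalar times a monomial. Descend $U$ to a number field and regard it as a form over $\mathbb Q$ by taking the trace of $b$. This preserves the surjectivity above and replaces $\Delta_Q$ by its norm, which is again a unit.

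Set $\delta(\rho)=\det A(\rho)^2/\det z$. It is multiplicative under direct sums, and $\delta(\rho^\vee)=\delta(\rho)$ by (2).

The representation $\rho_t$ can be defined for any transitive right $Q$-set $\Omega$, and it is a subrepresentation of the one for $Q$ with pulled-back weights. So $\delta(\rho_t)$ is a scalar times a monomial. Being invariant under $t\mapsto t^{-1}$, it is a constant $\delta_\Omega$.

If $\Omega'\to\Omega$ is a double cover, the permutation representation of $\Omega'$ is $\rho_1\oplus\rho_\sigma$ for some signs $\sigma$. Hence $\delta_{\Omega'}=\delta_\Omega^2$. Every $\Omega$ is reached from a point by a tower of double covers, so $\delta_\Omega=1$. Irreducible representations of $2$-groups are monomial, and therefore $\delta=1$ on all of them.

Using an invariant lattice, $A^2z^{-1}$ thus defines a compatible family of classes in $SK_1(\mathbb Z_2[Q])$. They are trivial by Lemma 2.2.

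Let $\rho\colon F\to GL_r(\mathbb Z_2)$ be trivial modulo $2$. Its reduction modulo $2^a$ factors through a $2$-quotient, so $\delta(\rho)\equiv1\pmod{2^a}$ for all $a$. Such representations are Zariski dense in $GL_r^m$. Hence $\det A(\rho)^2=\det z$ for every finite-dimensional $\rho$, and $A(\rho)$ is always invertible.

On the other hand, the surjectivity above provides $g_i\in GL(U)$ with $\pi_iE=\pi_i(E-1)g_i$. Let $\rho(x_i)$ be the transpose of $g_i$, acting on $U^*$. Then $A(\rho)$ annihilates the identity tensor in $U\otimes U^*$, a contradiction. ∎

*Proof of Proposition 4.2.* Let $Q$ dominate $Q_0$ and let $C$ be $Q$-regular. Then $b(C,IC)=0$. By Lemma 4.3, the span $IC$ is a submodule, and
$$b(IC,IC)\subset b(C,\mathcal AIC)=0.$$
So $IC=0$ by anisotropy. Thus $C$ lies in the submodule $U=\{v:Iv=0\}$, which is nondegenerate since $V$ is anisotropic. The matrix $G(t)$ of $U$ is Laurent for every $2$-quotient. Hence $U=0$ by Lemma 4.4. ∎

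It remains to prove Proposition 4.1. From now on, $V$ is the Seifert form of $L$, and $Q$ has girth greater than $48d^5$.

Let $W$ be the exterior of the discs; these have normal bundles by [KS, FQ]. The closed manifold $M=\partial W$ is the union of the exterior of $L$ and $m$ copies of $D^{2q}\times S^1$. Cap off the Seifert hypersurfaces to get closed hypersurfaces $\Sigma_i\subset M$, and let $Y$ be $M$ cut along them.

Choose a bouquet of circles $B\subset M$, based in $Y$, whose $i$-th loop $x_i$ leaves $Y$ through the positive side of $\Sigma_i$ and has no other intersection with the hypersurfaces. The $\Sigma_i$ define a map $f\colon M\to B$ whose restriction to $B$ is homotopic to the identity. We have
$$H_*(W,B;\mathbb F_2)=0,\qquad H_j(M,B;\mathbb F_2)=0\quad(j\le1).$$

By the mod $2$ version of Stallings' theorem [St], the map $F\to Q$ extends to $\pi_1(W)$. On $\pi_1(M)$ this extension agrees with the map induced by $f$, because $F$ surjects onto every finite $2$-group quotient of $\pi_1(M)$. We get covers $\Gamma\subset M_Q\subset W_Q$, and a lift $f\colon M_Q\to\Gamma$. The manifold $M_Q$ is assembled from copies $Y_g$ of $Y$, one per vertex, along copies $\Sigma_e$ of the $\Sigma_i$, one per edge.

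Since $\mathbb F_2[Q]$ is an iterated extension of trivial modules, the vanishing statements above also hold for $(W_Q,\Gamma)$ and $(M_Q,\Gamma)$. Consequently
$$\Pi_0=H_1(\Gamma;\mathbb Z)\ \subset\ \Pi=H_1(W_Q;\mathbb Z)/\text{torsion}$$
is a subgroup of finite *odd* index. Moreover, $H_1(M_Q)\to\Pi$ factors through $f_*$, as one checks on the finite index subgroup $H_1(\Gamma)$.

Let $\Lambda=k[\Pi]$ be the ring of functions on the torus $T=\operatorname{Hom}(\Pi,k^*)$, and let $\mathcal K$ be its field of fractions. Any $\Lambda$-module $X$ is a local system on $W_Q$. On $M_Q$ it is pulled back from $\Gamma$, where we describe it by weights $t_e\in\Pi_0$ equal to $1$ on a maximal tree.

Up to homotopy, $Y$ is obtained from the complement of the Seifert hypersurfaces by attaching $2q$-cells along null-homologous spheres. So $v\mapsto\operatorname{lk}(\cdot,v)$ identifies $V$ with $H^q(Y;\mathbb Q)$. We identify $V_i$ with $H^q(\Sigma_i;\mathbb Q)$ by $v\mapsto b(\cdot,v)$. The restrictions from $Y$ to the two sides of $\Sigma_i$ are then $\pi_iE$ and $\pi_i(E-1)$. Writing $Y_Q=\bigsqcup Y_g$, we obtain the following description.

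- **(a)** The coboundary $H^q(Y_Q;X)\to H^{q+1}(M_Q,Y_Q;X)$ is $\pm A(t)$, both groups being identified with $V\otimes X^Q$.
- **(b)** If $\xi\in H^q(M_Q;X)$ restricts to $y\in V\otimes X^Q$ on $Y_Q$, then its restriction to $\Sigma_e$, for $e=(g,i)$, is $\xi_e=\pi_iE\,y(g)$.
- **(c)** Let $v\in V_i$ and $x\in X$. The relative class $v\otimes x$ placed at the vertex $h$ maps to the Poincaré dual of $\pm v\otimes x$, viewed as a cycle on $\Sigma_{(h,i)}$.

**Lemma 4.5.** *There is $s\in\Lambda$ with $s(1)\neq0$ such that, for every $\Lambda[s^{-1}]$-module $Z$,*
$$H_*(W_Q,\Gamma;Z)=H^*(W_Q,\Gamma;Z)=0,\qquad H_1(M_Q,\Gamma;Z)=0.$$

*Proof.* These groups are computed by finite free complexes over $\Lambda$. At $1\in T$, the complexes become acyclic, in degrees $\le1$ for the last one. Lift the corresponding contractions to maps $h$ over $\Lambda$. Let $s$ be the product of the determinants of $\partial h+h\partial$ in the relevant degrees. After inverting $s$, these null-homotopic maps are invertible. ∎

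Let $\mathcal D_0$ be the set of irreducible components of $\{\Delta_Q=0\}$ in $T_0=\operatorname{Hom}(\Pi_0,k^*)$. The pro-$2$ group
$$Q\times\{\pm1\}\times\operatorname{Gal}(k/k_0)$$
acts on $\mathcal D_0$, with $-1$ acting by inversion; see (2). The covering $T\to T_0$ is Galois of odd degree, so each member of $\mathcal D_0$ has an odd number of components above it. Its stabilizer therefore fixes one of them. We can thus choose an invariant set $\mathcal D$ of irreducible hypersurfaces in $T$ containing exactly one component over each member of $\mathcal D_0$.

For $D\in\mathcal D$, let $R_D\subset\mathcal K$ be the discrete valuation ring of $D$, and set $X_D=\mathcal K/R_D$. For an edge $e$ with label $i$, let
$$N_e(D)\subset V_i\otimes k$$
be the smallest subspace such that $\xi_e\in N_e(D)\otimes_kX_D$ for all $\xi\in H^q(W_Q;X_D)$. This definition is independent of the trivialization over $\Sigma_e$. Hence $N_{ge}(gD)=N_e(D)$ for $g\in Q$, and the construction commutes with $\operatorname{Gal}(k/k_0)$.

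For $D,D'\in\mathcal D$, give $Z=X_D\otimes_kX_{D'}$ the diagonal action of $\Pi$. Write $DD'=\{\chi\chi':\chi\in D,\ \chi'\in D'\}$. We shall use the following fact.

> $(*)$ If $p\in\Lambda$ does not vanish identically on $DD'$, then $p$ acts injectively on $Z$.

Indeed, $Z$ is a union of modules having finite filtrations with quotients $k(D)\otimes_kk(D')$. This ring is a domain, and $p$ acts on it as the nonzero function $p(\chi\chi')$.

**Lemma 4.6.** *Let $\xi\in H^q(W_Q;X_D)$ and $\eta\in H^q(W_Q;X_{D'})$. Up to sign, the elements $j_e=b(\xi_e,\eta_e)\in Z$ are the coefficients of a twisted $1$-cycle on $\Gamma$. If $s$ does not vanish identically on $DD'$, then $j_e=0$ for every $e$.*

*Proof.* Let $c\in H_1(M_Q;Z)$ be Poincaré dual to the restriction of $\xi\cup\eta$. The coefficient of the cycle $f_*c$ on the edge $e$ is
$$\pm\langle\xi\cup\eta,[\Sigma_e]\rangle=\pm j_e.$$
Since $\xi\cup\eta$ is defined on $W_Q$, the class $c$ dies in $W_Q$.

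Pass to the coefficients $Z[s^{-1}]$. By Lemma 4.5, $c$ comes from $H_1(\Gamma;Z[s^{-1}])$, and this group injects into the homology of $W_Q$. So $c=0$ with these coefficients. A null-homologous $1$-cycle on a graph is zero, and $Z\to Z[s^{-1}]$ is injective by $(*)$. Hence every $j_e$ vanishes. ∎

Lemma 4.6 shows that $N_e(D)\perp N_e(D')$ whenever $DD'$ is dense in $T$. It also applies when $D'=D^{-1}$, since then $1\in DD'$.

If $DD'$ is not dense, its closure equals $\chi D'$ for every $\chi\in D$. So $D'$ is stable under $\chi^{-1}D$, and both $D$ and $D'$ are cosets of the same subtorus of codimension one. The elements of $\Pi$ that are trivial on this subtorus span a line $\ell\subset\Pi\otimes\mathbb Q$. We call $\ell$ the *direction* of these cosets.

The next lemma controls this remaining case. The last part of its proof is a standard argument on commuting probabilities; compare [Ne].

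**Lemma 4.7.** *Let $\ell$ be the direction of a member of $\mathcal D$, and let $S\subset Q$ be the stabilizer of $\ell$. Every connected subgraph of $S\backslash\Gamma$ with at most $d$ edges has first Betti number at most one.*

*Proof.* Let $c$ generate $\ell\cap\Pi_0$. Then $\Delta_Q$ vanishes on a coset $\{t^c=\alpha\}$. The subgroup $S'\subset S$ fixing $c$ has index at most two.

Choose an edge on which $c$ has nonzero coefficient. Put the weight $\tau$ on its $S'$-orbit and the weight $1$ on all other edges. Then $t^c$ is $\tau$ raised to a nonzero multiple of $|S'|$. So $\Delta_Q$ becomes a polynomial in $\tau$ with at least $|S'|$ distinct roots. It is nonzero at $\tau=1$.

The matrix $A=A_0+\tau A_1$ commutes with $S'$, and the image of $A_1$ lies in a free $k[S']$-module of rank at most $d$. Decomposing into irreducible representations $\varsigma$ of $S'$, we get
$$\Delta_Q=\prod_\varsigma\Delta_\varsigma^{\dim\varsigma},\qquad\deg\Delta_\varsigma\le d\dim\varsigma.$$
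Let $\kappa$ be the number of conjugacy classes of $S'$. Counting distinct roots gives
$$|S'|\le d\sum_\varsigma\dim\varsigma\le d\sqrt{\kappa\,|S'|},\qquad\text{so}\qquad\kappa\ge|S'|/d^2.$$

The number $\kappa$ is the sum, over the elements of $S'$, of the inverse size of their conjugacy class. Hence the set $\Xi$ of elements with at most $2d^2$ conjugates has at least $|S'|/2d^2$ members.

For $u\in S'$, two of the sets $\Xi,u\Xi,\dots,u^{2d^2}\Xi$ must meet. So some $u^j$ with $1\le j\le2d^2$ lies in $\Xi\Xi^{-1}$, and has at most $4d^4$ conjugates. Given $v\in S'$, it therefore commutes with some $v^l$, $1\le l\le4d^4$.

Suppose that a subgraph as in the statement has first Betti number at least two. Its loops provide words $u,v\in F$ of length at most $2d$ which generate a free group of rank two and map into a conjugate of $S$. Applying the above to $u^2$ and $v^2$, we find a nontrivial word $[u^{2j},v^{2l}]$ that dies in $Q$. Its length is at most $4d(4d^2+8d^4)\le48d^5$, contrary to the choice of $Q$. ∎

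**Lemma 4.8.** *For all $D,D'\in\mathcal D$ and every edge $e$, the subspaces $N_e(D)$ and $N_e(D')$ are orthogonal.*

*Proof.* For a line $\ell$, let $N_e(\ell)$ be the sum of the $N_e(D)$ over the cosets $D\in\mathcal D$ of direction $\ell$. Say that $\ell$ is *active* at $e$ if $N_e(\ell)$ is not isotropic.

For distinct lines, these subspaces are orthogonal by Lemma 4.6. So at most $\dim V_i$ lines are active at an edge with label $i$.

Fix a direction $\ell$ with stabilizer $S$, and let $\Gamma_\ell$ be the subgraph formed by the edges at which $\ell$ is active. The edge $(g,i)$ belongs to $\Gamma_\ell$ if and only if $g^{-1}\ell$ is active at $(1,i)$. Hence $S\backslash\Gamma_\ell$ has at most $\sum_i\dim V_i=d$ edges. By Lemma 4.7, its components have first Betti number at most one. The same is true of its finite cover $\Gamma_\ell$.

We may assume that $D$ and $D'$ both have direction $\ell$. Suppose that one of the cycles $(j_e)$ of Lemma 4.6 is nonzero. Its support lies in $\Gamma_\ell$ and has no vertex of valence one, so it is a disjoint union of embedded circles. If $\gamma$ is one of them, the monodromy along $\gamma$ fixes a nonzero element of $Z$. By $(*)$,
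$$\chi(\gamma)\chi'(\gamma)=1\qquad\text{for all }\chi\in D,\ \chi'\in D'.$$

Thus $\gamma$ takes a constant value $\alpha$ on $D$, and the value $\alpha^{-1}$ on $D'$. An embedded circle is primitive in $\Pi_0$, so the hypersurfaces $\{t^\gamma=\alpha^{\pm1}\}$ in $T_0$ are irreducible. They are therefore the images of $D$ and $D'$, and they are inverse to each other. By the choice of $\mathcal D$, it follows that $D'=D^{-1}$. But then all $j_e$ vanish by Lemma 4.6, a contradiction. ∎

For an edge $e$ with label $i$, set $N_i=\sum_{D\in\mathcal D}N_e(D)$. By equivariance, this subspace does not depend on $e$ and is defined over $k_0$. By Lemma 4.8, $N=\bigoplus_iN_i$ is isotropic. So $C=N^\perp$ is a graded subspace defined over $k_0$, with $C^\perp\subset C$.

**Lemma 4.9.** *The subspace $C$ is $Q$-regular.*

*Proof.* Let $v\in C$ and $u\in C$ be homogeneous, with labels $i$ and $j$. Fix $h\in Q$ and $D\in\mathcal D$, and write $R=R_D$. Let $[v]\in H_q(M_Q;R)$ be the class of $v$ on $\Sigma_{(h,i)}$.

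The module $\mathcal K/R$ is an injective cogenerator over $R$, and $\mathcal K/R$ with inverse monodromy is isomorphic to $X_{D^{-1}}$. So a class in $H_q(W_Q;R)$ vanishes if it pairs trivially with $H^q(W_Q;X_{D^{-1}})$. This holds for $[v]$, since $D^{-1}\in\mathcal D$ and $v\perp N$. Hence $[v]$ dies in $W_Q$, and its Poincaré dual extends to a class in $H^{q+1}(W_Q;R)$.

Since $q+1\ge2$, Lemma 4.5 gives $H^{q+1}(W_Q;\mathcal K)=0$. So the extension is the Bockstein of some $\xi\in H^q(W_Q;X_D)$.

By (c), the Poincaré dual of $[v]$ is represented, up to sign, by an $R$-valued cocycle $a$ which vanishes on $Y_Q$ and has relative class $v\otimes\delta_h$. Here $\delta_h$ is the delta function at $h$. Lift $\xi|_{M_Q}$ to a $\mathcal K$-valued cochain. After correcting this lift by an $R$-valued cochain, its coboundary is $\pm a$. Its restriction to $Y_Q$ is then a cocycle. By (a), the class of that cocycle is
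$$y=\pm A(t)^{-1}(v\otimes\delta_h).$$
By (b), for every $g\in Q$ we obtain
$$\xi_{(g,j)}\equiv\pm\pi_jG_{g,h}v\pmod R.$$
The left-hand side lies in $N\otimes X_D$, and $u\perp N$. Therefore $b(u,G_{g,h}v)\in R$.

The function $b(u,G_{g,h}v)$ is a rational function on $T_0$ whose denominator divides $\Delta_Q$. We have shown that it has no pole along the image of $D$, for every $D\in\mathcal D$. These images are all the components of $\{\Delta_Q=0\}$. So it is a Laurent polynomial. ∎

This proves Proposition 4.1, and with it Theorem 3.1. ∎
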